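\documentclass[a4paper]{article}
\usepackage[a4paper,includeheadfoot,margin=2.54cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{microtype}
\usepackage{cite}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Li}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\tab}{tab}
\DeclareMathOperator{\id}{id}

\title{Routing in General Graphs without Dynamic Headers:\\
Stretch $4k-5$ is Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected graph with $n$ vertices. A \emph{routing scheme} gives
every vertex of $G$ a short \emph{label} and a \emph{table}, and it moves
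packets through $G$ by local decisions. Its \emph{stretch} is the worst ratio
between the length of a route and the distance of its endpoints. In 2001,
Thorup and Zwick obtained stretch $4k-5$ with tables of $\Ot(n^{1/k})$ bits.
Several later schemes have smaller stretch, but they all use a \emph{dynamic
header}, which is rewritten while the packet travels.

We determine the optimal trade-off between stretch and table size without
dynamic headers. For every fixed integer $k\geq 2$ and every fixed $\alpha$ with
$4k-5\leq\alpha<4k-1$, tables of $n^{1/k}$ bits are necessary and sufficient for
stretch $\alpha$ with poly-logarithmic labels, up to poly-logarithmic factors.
The upper bound needs no header at all. The lower bound, our main contribution,
does not rely on the girth conjecture. It holds in unweighted graphs, with
designer ports, for expected stretch, and if the source may attach a read-only
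header of any length. It also shows that $\Omega(\log n)$ rewritable bits are
needed to beat the stretch of Thorup and Zwick. Previous lower bounds did not
exclude stretch $2k-1$ with tables of $\Ot(n^{1/k})$ bits, even under the girth
conjecture.
\end{abstract}

\section{Introduction}

In the \emph{routing problem}, we must prepare a network so that packets can
find their targets without a global view~\cite{PelegUpfal}. During the
preprocessing, each vertex receives a \emph{label}, which is its address, and a
\emph{table}, which is its private memory. Afterwards, a vertex that holds a
packet chooses the next edge from its table and from what is written on the
packet. We would like short labels, small tables, and a small \emph{stretch},
that is, routes that are not much longer than shortest paths.

Routing models differ in what may be written on the packet. In a
\emph{headerless}, or \emph{stateless}, scheme, the packet carries only the
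label of its target. This is the familiar principle of destination-based
forwarding. A scheme with a \emph{static header} lets the source add
information that the other vertices can read. A scheme with a \emph{dynamic
header} also lets them write. Then a packet can, for example, fetch directions
from a nearby vertex and come back.

For general weighted graphs and every integer $k\geq 2$, Thorup and
Zwick~\cite{TZ01} gave a scheme with poly-logarithmic labels, tables of
$\Ot(n^{1/k})$ bits, and stretch $4k-5$.\footnote{The notation $\Ot(\cdot)$
hides poly-logarithmic factors in $n$. Logarithms are binary, and ``table size''
always means the size of the largest table.} Its header is static: the source
selects a tree, and the packet stays in this tree. Distance oracles of the same
total size achieve stretch $2k-1$~\cite{TZ05}, and it has long been a central
question how far routing can go below $4k-5$; see~\cite{Chechik,RodittyTov}.
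Chechik~\cite{Chechik} reached stretch about $3.68k$ in unweighted graphs.
Roditty and Tov~\cite{RodittyTov} reached $4k-7+\eps$ for $k\geq3$, with tables
that grow with the logarithm of the aspect ratio. Recently, Chechik, Kadria,
Lifshitz, and Roditty~\cite{CKLR} obtained about $3.05k$ in unweighted graphs.
If only the average table size is bounded, they even get expected stretch
$2k-1$, improving on~\cite{KadriaRoditty}. All these improvements use dynamic
headers.

The known lower bounds are much weaker. Peleg and Upfal~\cite{PelegUpfal} showed
that constant stretch requires polynomial tables, and stretch below $3$ requires
linear tables~\cite{GavoilleGengler,Zinovyev}. Under the girth conjecture of
Erd\H{o}s, stretch below $2k+1$ requires tables of $\Omega(n^{1/k})$
bits~\cite{TZ01,Zinovyev}. Abraham, Gavoille, and Malkhi~\cite{AGM} proved such a
bound without the conjecture, but only for \emph{name-independent} schemes, which
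cannot choose the labels. These bounds apply to dynamic headers as well. To our
knowledge, nothing stronger was known for headerless schemes. Thus, with tables
of $\Ot(n^{1/k})$ bits and no dynamic header, the best stretch was only known to
lie between $2k-1$ (conditionally) and $4k-5$.

In unit disk graphs, dynamic headers turn out to be dispensable. Mulzer and
Willert~\cite{MulzerWillert} achieve stretch $1+\eps$ there without any header.
Their idea is to let each vertex select a tree afresh. The length of the route
is then controlled by a potential that pays for every hop, even if the tree
changes on the way.

Here, we find out exactly how far headerless routing goes in general graphs.
First, the potential argument removes the header from the scheme of Thorup and
Zwick at no loss in the stretch (Theorem~\ref{thm:upper}). Second, no scheme
without a dynamic header can do better: every fixed stretch below $4k-1$ requires
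tables of $n^{1/k}/\log^{O(k)}n$ bits, if the labels are poly-logarithmic
(Theorem~\ref{thm:lower}). Hence, the optimal table size is $n^{1/2}$ for stretch
in $[3,7)$, it is $n^{1/3}$ for stretch in $[7,11)$, and so on, up to
poly-logarithmic factors. For $k\geq3$, this also gives a polynomial separation
between routing with and without dynamic headers.

The upper bound is a light modification of~\cite{TZ01}, and hierarchies of the
same kind have been used for stateless routing before, by Lenzen and
Patt-Shamir~\cite{LenzenPattShamir}. The main work is the lower bound. It uses a
random graph that has many short cycles, and it shows that a scheme cannot find
them. The proof is in the tradition of incompressibility arguments for
routing~\cite{BHV,AGM}. Its basic tool, Lemma~\ref{lem:predict}, is similar in
spirit to presampling for random oracles with advice~\cite{Unruh,CDGS}.

\section{Preliminaries}

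The input is a simple, connected, undirected graph $G=(V,E)$ with $n\geq 2$
vertices and positive edge weights. We write $|uv|$ for the weight of the edge
$uv$ and $d(u,v)$ for the distance between two vertices. For $A\subseteq V$, we
set $d(v,A)=\min_{w\in A}d(v,w)$, with $d(v,\emptyset)=\infty$. A \emph{path}
never repeats a vertex, while a \emph{walk} may do so.

\subparagraph*{Graph Access Model.}
Each vertex $v$ comes with a unique identifier $v_{\id}\in\{1,\dots,n\}$. The
edges at $v$ have distinct \emph{port numbers} from $\{1,\dots,n\}$. These are
part of the input in the \emph{fixed-port model}, and they are chosen by the
scheme in the \emph{designer-port model}. As in~\cite{MulzerWillert}, we let $v$
use a function $\beta_v$ that tells it the port of a neighbor with a given
identifier. Our upper bound works with fixed ports and does not use $\beta_v$.
Our lower bound allows both designer ports and $\beta_v$.

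\subparagraph*{Routing Schemes.}
A routing scheme for $n$-vertex graphs assigns two bit strings to each vertex
$v$ of the input, the label $\ell(v)$ and the table $\tab(v)$. If $v$ needs its
own label, it keeps it in its table. A packet from $s$ to $t$ carries $\ell(t)$,
a \emph{static header}
\[
  H=\eta(s_{\id},\tab(s),\beta_s,\ell(t))
\]
of arbitrary length, and a string $x$ of $b$ \emph{dynamic bits}, initially all
zero. A vertex $v\neq t$ that holds the packet evaluates the \emph{routing
function}
\[
  (p,x')=\sigma(v_{\id},\tab(v),\beta_v,\ell(t),H,x),
\]
replaces $x$ by $x'$, and sends the packet through port $p$. The functions
$\eta$ and $\sigma$ may depend on $n$, but not on $G$. We do not restrict their
running time. The scheme has \emph{no dynamic header} if $b=0$, and it is
\emph{headerless} if, in addition, $H$ is always empty.

The scheme is \emph{correct} if every packet reaches its target. The walk up to
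that moment is the \emph{route}, and its length is $\delta(s,t)$. The scheme has
\emph{stretch} $\alpha$ if $\delta(s,t)\leq\alpha\cdot d(s,t)$ for all inputs and
all $s,t\in V$.

\section{Building Blocks}

We collect two known tools for the upper bound, and we prove a lemma on random
maps for the lower bound.

\subsection{Trees and Landmarks}

The first tool is due to Fraigniaud and Gavoille~\cite{FraigniaudGavoille} and to
Thorup and Zwick~\cite{TZ01}.

\begin{lemma}\label{lem:tree}
The vertices of a tree with at most $n$ vertices and fixed port numbers from
$\{1,\dots,n\}$ can be given \emph{tree labels} of $O(\log^2n/\log\log n)$ bits
such that the tree labels of $u\neq v$ determine the first port on the path from
$u$ to $v$.
\end{lemma}

The second tool is the landmark hierarchy of Thorup and Zwick~\cite{TZ01}.

\begin{lemma}\label{lem:landmarks}
Let $k\geq2$. There are sets
$V\supseteq A_1\supseteq\dots\supseteq A_{k-1}\neq\emptyset$ and $A_k=\emptyset$
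such that for all $v\in V$ and $1\leq i\leq k-1$, the sets
\[
  C(v)=\{t\in V\mid d(v,t)<d(t,A_1)\}\quad\text{and}\quad
  B_i(v)=\{w\in A_i\mid d(v,w)<d(v,A_{i+1})\}
\]
have $O(n^{1/k}\log n)$ elements.
\end{lemma}

\begin{proof}
By~\cite[Theorem~3.1]{TZ01}, there is a set $A_1$ of $O(n^{1-1/k}\log n)$
vertices with $|C(v)|\leq4n^{1/k}$ for all $v$. We may take it to be non-empty.
Let $q=\lceil4n^{1/k}\ln n\rceil$ and $1\leq i\leq k-2$. If $|A_i|\leq q$, we set
$A_{i+1}=A_i$. Otherwise, $A_{i+1}$ consists of $\lfloor|A_i|/n^{1/k}\rfloor$
independent uniform samples from $A_i$. They miss the $q$ elements of $A_i$
nearest to a given vertex with probability at most $n^{-2}$. Hence, some choice
gives $|B_i(v)|<q$ for all $v$. Finally, $B_{k-1}(v)=A_{k-1}$ has at most
$\max\{q,|A_1|n^{-(k-2)/k}\}$ elements.
\end{proof}

\subsection{Predicting a Random Map}\label{sec:predict}

Let $\Li$ and $T$ be finite sets, let $h\geq1$ be an integer, and let
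$X\colon\Li\to T$ be a uniformly random map. We show that few values of $X$ can
be guessed from a small number of other values, even with some advice.

A \emph{predictor} $U$ assigns a set $U(F,e)\subseteq T$ to every partial map $F$
from $\Li$ to $T$ and every $e\in\Li$. It must be \emph{monotone}: if $F'$ extends
$F$, then $U(F,e)\subseteq U(F',e)$. We say that $U$ \emph{predicts} $e$ if
\[
  X(e)\in U(X|_C,e)\quad\text{for some $C\subseteq\Li\setminus\{e\}$ with $|C|\leq h$.}
\]
The set $C$ may depend on $X$. Let $Z_U(X)$ be the number of predicted elements,
and let
\[
  \mu_U(F)=\sum_{e\in\Li}\frac{|U(F,e)|}{|T|}.
\]

\begin{lemma}\label{lem:predict}
Let $y,z\geq0$, and fix a family of at most $2^y$ predictors. With probability at
least $1-\exp(-z)$, every predictor $U$ in the family satisfies
$Z_U(X)<4h\,(2\mu_U(X)+y+z)$.
\end{lemma}

\begin{proof}
Fix a predictor $U$. Independently of $X$, we \emph{hide} each element of $\Li$
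with probability $1/(2h)$. Let $I$ be the set of hidden elements, let
$F=X|_{\Li\setminus I}$, and let $Z'$ be the number of $e\in I$ with
$X(e)\in U(F,e)$.

First, condition on $I$ and $F$. The values $X(e)$, for $e\in I$, are still
independent and uniform. An event of probability $p$ with indicator $\xi$
satisfies $\Ex[\exp(\xi)]\leq1+2p\leq\exp(2p)$. Hence, the conditional
expectation of $\exp(Z')$ is at most $\exp(2\mu_U(F))$, and so
$\Ex[\exp(Z'-2\mu_U(F))]\leq1$.

Second, condition on $X$. Let $e$ be predicted through the set $C$. With
probability at least $\frac1{2h}(1-\frac1{2h})^h\geq\frac1{4h}$, the element $e$
is hidden and no element of $C$ is. In this case, $e$ contributes to $Z'$, by
monotonicity. Thus, $\Ex_I[Z']\geq Z_U(X)/(4h)$. Monotonicity also gives
$\mu_U(F)\leq\mu_U(X)$. By Jensen's inequality,
\[
  \Ex_X\Big[\exp\Big(\frac{Z_U(X)}{4h}-2\mu_U(X)\Big)\Big]
  \leq\Ex_X\Ex_I\big[\exp(Z'-2\mu_U(F))\big]\leq1.
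\]
By Markov's inequality, $U$ violates the claimed bound with probability at most
$\exp(-y-z)$. A union bound over the family completes the proof.
\end{proof}

\section{A Headerless Scheme with Stretch {\boldmath$4k-5$}}

Let $k\geq2$, and take the sets from Lemma~\ref{lem:landmarks}. For
$1\leq i\leq k-1$, let $F_i$ be a spanning shortest path forest with root set
$A_i$. Let $p_i(v)$ be the root of the tree that contains $v$. The path in $F_i$
from $v$ to $p_i(v)$ has length $d(v,A_i)$. We number the vertices of $F_i$ in
postorder, so that the descendants of each vertex form an interval, and we apply
Lemma~\ref{lem:tree} to each tree.

The label of $v$ contains $v_{\id}$ and, for each $i$, the identifier of $p_i(v)$,
the postorder number and the interval of $v$ in $F_i$, and the tree label of $v$
in $F_i$. The table of $v$ contains $\ell(v)$ and the sets $C(v)$ and $B_i(v)$.
For each vertex $w\neq v$ in these sets, it also contains the first port on a
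shortest path from $v$ to $w$.

A vertex $v\neq t$ forwards a packet for $t$ by the first rule that applies.
\begin{enumerate}[(1)]
\item If $t\in C(v)$, it uses the port stored for $t$.
\item If $v$ is an ancestor of $t$ in some forest $F_i$, it takes the smallest such
  $i$ and sends the packet towards $t$ in $F_i$.
\item Otherwise, it takes the smallest index $i=i(v)$ with $p_i(t)\in B_i(v)$ and
  uses the port stored for $p_i(t)$.
\end{enumerate}
The index $i(v)$ exists because $B_{k-1}(v)=A_{k-1}$. In rule~(3), we have
$v\neq p_i(t)$, since otherwise rule~(2) would apply. The rules need only
$\tab(v)$ and $\ell(t)$.

We call $v$ \emph{direct} if $v=t$ or if one of the first two rules applies.
Following~\cite{MulzerWillert}, we measure the progress by a potential that
distinguishes between moving towards a root and moving away from it:
\[
  \theta(v)=
  \begin{cases}
    d(v,t), & \text{if $v$ is direct,}\\
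    d(v,p_{i(v)}(t))+d(p_{i(v)}(t),t), & \text{otherwise.}
  \end{cases}
\]

\begin{lemma}\label{lem:potential}
If $v$ forwards the packet to $v'$, then $\theta(v)\geq\theta(v')+|vv'|$.
\end{lemma}

\begin{proof}
Suppose that $v$ is direct. Then $v'$ lies on a shortest path from $v$ to $t$, so
it is enough to see that $v'$ is direct. After rule~(1), we have
$d(v',t)<d(v,t)<d(t,A_1)$, and hence $t\in C(v')$. After rule~(2), the vertex $v'$
is $t$ or an ancestor of $t$.

Now suppose that $v$ is not direct. Let $i=i(v)$ and $w=p_i(t)$. Since
$d(v,w)=|vv'|+d(v',w)$, we must show that $\theta(v')\leq d(v',w)+d(w,t)$. If $v'$
is direct, this is the triangle inequality. Otherwise, we observe that
\[
  d(v',w)=d(v,w)-|vv'|<d(v,A_{i+1})-|vv'|\leq d(v',A_{i+1}).
\]
Thus, $w\in B_i(v')$, and $j=i(v')$ is at most $i$. If $j=i$, we are done. If
$j<i$, then $w\in A_{j+1}\subseteq A_j$. This gives
$d(v',p_j(t))<d(v',A_{j+1})\leq d(v',w)$ and $d(p_j(t),t)\leq d(w,t)$, and the
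claim follows.
\end{proof}

The next estimate is the one of Thorup and Zwick~\cite{TZ01}.

\begin{lemma}\label{lem:start}
For every vertex $s$, we have $\theta(s)\leq(4k-5)\,d(s,t)$.
\end{lemma}

\begin{proof}
We may assume that $s$ is not direct. Then $t\notin C(s)$, so
$d(t,A_1)\leq d(s,t)$. Let $i=i(s)$. For $j<i$, we have $p_j(t)\notin B_j(s)$, and
therefore
\[
  d(t,A_{j+1})\leq d(s,t)+d(s,A_{j+1})\leq d(s,t)+d(s,p_j(t))\leq2d(s,t)+d(t,A_j).
\]
Hence, $d(t,A_i)\leq(2i-1)d(s,t)$, and
$\theta(s)\leq d(s,t)+2d(t,A_i)\leq(4i-1)d(s,t)$. Finally, $i\leq k-1$.
\end{proof}

\begin{theorem}\label{thm:upper}
For every integer $k\geq2$, there is a headerless routing scheme for weighted
$n$-vertex graphs in the fixed-port model with stretch $4k-5$, labels of
$O(k\log^2n/\log\log n)$ bits, and tables of $O(kn^{1/k}\log^2n)$ bits.
\end{theorem}

\begin{proof}
The sizes follow from Lemmas~\ref{lem:tree} and~\ref{lem:landmarks}. The potential
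is non-negative, and by Lemma~\ref{lem:potential}, each hop lowers it by at least
the weight of the edge. Thus, the packet arrives, and $\delta(s,t)\leq\theta(s)$.
Now apply Lemma~\ref{lem:start}.
\end{proof}

\section{A Lower Bound for Stretch below {\boldmath$4k-1$}}

In the scheme above, every vertex has a single exit for each target. Without a
dynamic header, this is true for any scheme, once the source is fixed. With $b$
dynamic bits, there are at most $2^b$ exits. This is the only property of the
header that we will use.

Our graph joins \emph{hubs} to \emph{targets} by random \emph{links}. If the
stretch is below $4k-1$, then a hub must reach each target linked to it through
at most $2k-1$ hubs. We derive a contradiction in two steps. First, the tables of
the hubs and the labels of the targets are too small to record the links. So the
scheme must also have such routes for a constant fraction of \emph{all}
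hub-target pairs. Second, this is impossible. The routes from a few sources to a
common target must merge at some hub. If they merge early, we can predict the
links into this hub from the graph alone. If they merge late, then there are so
many different merging points that we can afford the tables around the sources
as advice, and again we can predict the links.

\subsection{A Random Network}\label{sec:network}

Fix positive integers $k$, $K$, $L$, and $M$. Later, $K$ will be the number of
exits, $L$ the label size, and $M$ the table size. We set
\[
  h=8k,\qquad D=64hL,\qquad Q=(2KD)^h,\qquad\Delta=Q^2M.
\]
Let $T$ be a set of $Q^5\Delta^k$ \emph{targets}, and let $S$ be a set of
$N=|T|/(2\Delta)$ \emph{hubs}. Each hub has $\Delta$ private \emph{relays}, and it
is joined to each of them by an edge that we call a \emph{spoke}. Each relay has
$D$ \emph{links}. The links of a hub are the $\Delta D$ links of its relays. The
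set $\Li$ of all links has size $|\Li|=N\Delta D=D|T|/2$. Until the end of
Section~\ref{sec:few}, we assume that
\begin{equation}\label{eq:L}
  |\Li|\leq2^L.
\end{equation}
In particular, $N\leq|T|\leq2^L$ and $Q\leq2^L$.

For a partial map $F$ from $\Li$ to $T$, let $G_F$ be the following multigraph on
the hubs, relays, and targets. It contains all spokes, and each link $e$ in the
domain of $F$ is an edge between its relay and the target $F(e)$. Our network is
$G_X$, for a uniformly random map $X\colon\Li\to T$.

We call $X$ \emph{tame} if all targets have degree at most $D$ in $G_X$. The
degree of a target is binomial with mean $D/2$. By Chernoff's bound,
\begin{equation}\label{eq:tame}
  \Pr[X\text{ is not tame}]\leq|T|\exp(-D/6)\leq2^{-L}.
\end{equation}

Suppose that each hub has a \emph{list} of at most $K$ of its relays. A path
\emph{deviates} at a hub $v$ if it leaves $v$ towards a relay that is not on the
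list of $v$. If all lists are empty, every departure from a hub is a deviation.

\begin{lemma}\label{lem:count}
Let $X$ be tame, let $s$ be a hub, let $f\geq0$ be an integer, and fix the lists.
At most $Q\Delta^f$ paths in $G_X$ start at $s$, have at most $h$ edges, and
deviate at most $f$ times.
\end{lemma}

\begin{proof}
At a relay or a target, a path can continue in at most $D$ ways. At a hub, it can
continue in at most $K$ ways without deviating. Thus, we can describe the path by
a word of length $h$ over the alphabet
$\{1,\dots,KD\}\cup\{\text{deviate},\text{stop}\}$, together with $f$ numbers from
$\{1,\dots,\Delta\}$ for the deviations. There are at most
$(KD+2)^h\Delta^f\leq Q\Delta^f$ such descriptions.
\end{proof}

\subparagraph*{Guides.}
We now abstract from the routing function. A \emph{state} is a string of
$2L\Delta$ bits, and an \emph{address} is a string of $2L$ bits. A \emph{guide}
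$\Gamma$ takes a hub $s$ with a state $\tau$, a hub $v$ with a state $\tau'$, and
an address $\lambda$. It returns a list $\Gamma(s,\tau,v,\tau',\lambda)$ of at most
$K$ relays of $v$. We fix a guide before $X$ is drawn.

An \emph{assignment} $A$ gives a state $\tau(v)$ to every hub $v$ and an address
$\lambda(t)$ to every target $t$. It may be chosen after $X$ is drawn. For $s\in S$
and $t\in T$, a path is \emph{$(s,t)$-guided} if
\begin{enumerate}[(i)]
\item it starts at $s$, has at most $h$ edges, and contains at most $2k-1$ hubs; and
\item it never deviates from the lists $\Gamma(s,\tau(s),v,\tau(v),\lambda(t))$,
  for $v\in S$.
\end{enumerate}
There is no constraint on the decisions at relays and targets. The assignment
\emph{serves} the pair $(s,t)$ if $G_X$ contains an $(s,t)$-guided path that ends
at $t$. Let $\gamma(A,X)$ be the fraction of pairs in $S\times T$ that are served.
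We call $A$ \emph{complete} for $X$ if it serves $(s,X(e))$ for every hub $s$ and
every link $e$ of $s$.

\subsection{Complete Assignments Serve Many Pairs}

\begin{lemma}\label{lem:many}
With probability at least $1-\exp(-2)-2^{-L}$, every assignment $A$ that is
complete for $X$ has $\gamma(A,X)>1/(16h)$.
\end{lemma}

\begin{proof}
For each assignment $A$, we define a predictor $U_A$. Let $e$ be a link of the
relay $x$ of the hub $s$. Then $U_A(F,e)$ consists of all targets $t$ for which
$G_F$ contains an $(s,t)$-guided path that ends at $t$ or at $x$. This is monotone
in $F$. The number of assignments is $2^y$, where
\[
  y=2L\Delta N+2L|T|=6L\Delta N=\frac{6|\Li|}{64h}.
\]
We assume that $X$ is tame and that the conclusion of Lemma~\ref{lem:predict}
holds for this family, with $z=2$. By~\eqref{eq:tame}, this happens with the
stated probability.

Let $A$ be complete. We claim that $U_A$ predicts every link. Let $e$, $x$, and $s$
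be as above, let $t=X(e)$, and take an $(s,t)$-guided path that ends at $t$. If it
uses $e$, then $e$ is its last edge, and we remove this edge. In either case, we
have an $(s,t)$-guided path that avoids $e$ and ends at $t$ or at $x$. Its links
form the required set $C$. Hence, $Z_{U_A}(X)=|\Li|$.

Next, we count the pairs $(e,t)$ with $t\in U_A(X,e)$. Paths that end at $t$
account for $\Delta D\cdot\gamma(A,X)N|T|$ such pairs. For each $s$ and $t$, there
are at most $Q$ paths that are $(s,t)$-guided, by Lemma~\ref{lem:count} with $f=0$.
So paths that end at a relay account for at most $N|T|QD$ pairs. Thus,
$\mu_{U_A}(X)\leq|\Li|\,(\gamma(A,X)+Q/\Delta)$. We divide the inequality of
Lemma~\ref{lem:predict} by $4h|\Li|$ and get
\[
  \frac1{4h}<2\gamma(A,X)+\frac{2Q}{\Delta}+\frac6{64h}+\frac2{|\Li|}
  \leq2\gamma(A,X)+\frac6{64h}+\frac4Q\leq2\gamma(A,X)+\frac1{8h}.
\]
The last step uses $Q\geq128h$. The lemma follows.
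\end{proof}

\subsection{No Assignment Serves Many Pairs}\label{sec:few}

Fix a set $R$ of $Q^2$ hubs, the \emph{sources}. Given $X$ and an assignment, we
call a target $t$ \emph{popular} if $(s,t)$ is served for at least $Q^2/(2D)$
sources $s$. We first show that many routes to a popular target merge at one hub.

\begin{lemma}\label{lem:junction}
Let $X$ be tame, and let $t$ be popular. There are a hub $w$ and an integer $i$
with $1\leq i\leq2k-2$ such that the following holds.
\begin{enumerate}[(i)]
\item There is a path from $w$ to $t$ that has at most $h$ edges and contains
  exactly $i$ hubs.
\item For at least $D$ links $e$ of $w$, there are a source $s$ and an
  $(s,t)$-guided path that ends at $X(e)$, avoids $e$, and contains at most
  $2k-1-i$ hubs.
\end{enumerate}
\end{lemma}

\begin{proof}
For each source $s$ such that $(s,t)$ is served, choose one $(s,t)$-guided path
that ends at $t$. The suffixes of these paths form a rooted tree of depth at most
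$h$. Its root is the trivial path $t$, and the parent of any other suffix is
obtained by deleting the first edge. Paths from different sources are different
nodes, so the tree has at least $Q^2/(2D)>Q\geq(D+1)^h$ nodes. Hence, some suffix
$P$ has more than $D$ children.

A suffix that starts at a target or at a relay has at most $D$ children. Thus, $P$
starts at a hub $w$. Let $i$ be the number of hubs on $P$. This gives~(i).

The children of $P$ start at different relays of $w$. Let $x$ be one of them, and
take a chosen path that ends with $x$ followed by $P$. This path starts at a hub,
and $w$ is the only hub adjacent to $x$. So the path enters $x$ through a link $e$,
coming from $X(e)$. Its prefix up to $X(e)$ is $(s,t)$-guided, avoids $e$, and
contains at most $2k-1-i$ hubs. Since the prefix contains its source, we have
$i\leq2k-2$. Different relays give different links, which proves~(ii).
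\end{proof}

For each popular target $t$, we pick one such pair $(w,i)$. We call $w$ the
\emph{junction} and $i$ the \emph{type} of $t$.

\begin{lemma}\label{lem:few}
With probability at least $1-1/D$, no assignment serves more than a
$1/D$-fraction of the pairs in $R\times T$.
\end{lemma}

\begin{proof}
For $1\leq i\leq2k-2$, let $m_i=\lceil Q^3\Delta^{k-i}\rceil$. We define a family
of predictors for each type $i$. A predictor in this family is specified by
\begin{itemize}
\item a set $W$ of exactly $m_i$ hubs, with an address $\lambda_w$ for each
  $w\in W$; and
\item a set $Y$ of at most $m_i/\Delta$ hubs, with a state $\tau_v$ for each
  $v\in Y$.
\end{itemize}
For $s\in R$ and $w\in W$, we define the \emph{$(s,w)$-list} of a hub $v$ as
$\Gamma(s,\tau_s,v,\tau_v,\lambda_w)$ if both $s$ and $v$ lie in $Y$, and as the
empty list otherwise. If $e$ is a link of a hub $w\in W$, then $U(F,e)$ is the set
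of all targets that are reached in $G_F$ by a path with the following properties:
it starts at some $s\in R$, has at most $h$ edges, and deviates at most $k-1$ times
from the $(s,w)$-lists. For all other links, $U(F,e)$ is empty. This is monotone
in $F$.

Since $N\leq2^L$, the size of the family is at most
\[
  \big(N2^{2L}\big)^{m_i}\cdot\big(N2^{2L\Delta}+1\big)^{m_i/\Delta}\leq2^{6Lm_i}.
\]
If $X$ is tame, Lemma~\ref{lem:count} gives $|U(X,e)|\leq|R|\cdot Q\Delta^{k-1}$, and
thus
\[
  \mu_U(X)\leq m_i\Delta D\cdot\frac{Q^3\Delta^{k-1}}{Q^5\Delta^k}\leq m_i.
\]
We apply Lemma~\ref{lem:predict} to each family, with $z=L$. By~\eqref{eq:tame},
the following holds with probability at least
$1-2k\cdot2^{-L}\geq1-2k/Q\geq1-1/D$. The map $X$ is tame, and for every $i$, every
predictor $U$ in the $i$-th family satisfies
\begin{equation}\label{eq:Z}
  Z_U(X)<4h\,(2m_i+6Lm_i+L)\leq36hLm_i<Dm_i.
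\end{equation}

Fix such an $X$, and suppose that some assignment $(\tau,\lambda)$ serves more than
$|R||T|/D$ pairs in $R\times T$. The targets that are not popular account for at
most $|R||T|/(2D)$ of these pairs. So at least $|T|/(2D)$ targets are popular. At
least $|T|/(4kD)\geq|T|/Q$ of them have the same type $i$. By
Lemma~\ref{lem:junction}(i) and Lemma~\ref{lem:count} with empty lists, a hub is the
junction of at most $Q\Delta^i$ targets of type $i$. Hence, these targets have at
least $|T|/(Q^2\Delta^i)=Q^3\Delta^{k-i}$ different junctions. Let $W$ consist of
$m_i$ of them. For each $w\in W$, choose a target $t_w$ of type $i$ with junction
$w$, and set $\lambda_w=\lambda(t_w)$.

If $i\geq k$, let $Y=\emptyset$. If $i<k$, let $Y$ be the set of hubs that are
reached in $G_X$ by a path that starts in $R$, has at most $h$ edges, and departs
from hubs at most $k-i-1$ times. Lemma~\ref{lem:count} with empty lists shows that
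$|Y|\leq Q^3\Delta^{k-i-1}=m_i/\Delta$. We set $\tau_v=\tau(v)$ for $v\in Y$. These
choices specify a predictor $U$ in the $i$-th family.

Let $w\in W$, and let $e$ be one of the links that Lemma~\ref{lem:junction}(ii)
provides for $t_w$. Let $P'$ be the corresponding $(s,t_w)$-guided path. It ends at
$X(e)$, avoids $e$, and contains at most $2k-1-i$ hubs. We claim that $P'$ deviates
at most $k-1$ times from the $(s,w)$-lists.

\subparagraph*{Case 1: $i\geq k$.}
Then $P'$ contains at most $k-1$ hubs, and the claim is immediate.

\subparagraph*{Case 2: $i<k$.}
The first $k-i$ hubs of $P'$ (or all of them, if there are fewer) lie in $Y$, and
$s$ is among them. For each such hub $v$, the $(s,w)$-list equals
$\Gamma(s,\tau(s),v,\tau(v),\lambda(t_w))$. Since $P'$ is $(s,t_w)$-guided, it does
not deviate at $v$. At most $(2k-1-i)-(k-i)=k-1$ hubs remain.

\medskip
Thus, $U$ predicts $e$, with the links of $P'$ as the set $C$. Each of the $m_i$
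hubs in $W$ has at least $D$ such links, and different hubs have different links.
Hence, $Z_U(X)\geq Dm_i$, contradicting~\eqref{eq:Z}.
\end{proof}

\begin{corollary}\label{cor:guide}
For every guide, the probability that there is a complete assignment for $X$ is
less than $1/2$.
\end{corollary}

\begin{proof}
Let $\gamma^*(X)=\max_A\gamma(A,X)$. Since $Q^2$ divides $N$, we can partition $S$
into blocks of $Q^2$ hubs. For each block $R$, consider the largest fraction of
$R\times T$ that any assignment serves. By Lemma~\ref{lem:few}, its expectation is
at most $2/D$. The average of these fractions is at least $\gamma^*(X)$, so
$\Ex[\gamma^*(X)]\leq2/D$. By Markov's inequality, $\gamma^*(X)>1/(16h)$ holds with
probability at most $32h/D=1/(2L)$. By Lemma~\ref{lem:many}, a complete assignment
exists with probability at most $1/(2L)+\exp(-2)+2^{-L}$. This is less than $1/2$,
because~\eqref{eq:L} implies $L\geq8$.
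\end{proof}

\subsection{From Routing Schemes to Guides}

Let $a\geq2$ and $n$ be integers with
\begin{equation}\label{eq:n}
  a\,(Q^8M)^k\leq n\leq2^L.
\end{equation}
We turn $G_X$ into a simple, connected, unweighted graph $\widehat G_X$ with $n$
vertices. First, we replace each link by a path with $a$ edges. Then we add a new
vertex $o$, and we join it to each hub and each target by a separate path with
$2ka$ edges. So far, the number of vertices is
\[
  N\Delta+(a-1)|\Li|+2ka(N+|T|)+1\leq2a|\Li|=aDQ^{2k+5}M^k\leq a\,(Q^8M)^k\leq n.
\]
In particular, \eqref{eq:n} implies~\eqref{eq:L}. Finally, we attach leaves to $o$
until there are exactly $n$ vertices. We fix the identifiers independently of $X$.
Each hub has $\Delta+1$ neighbors, and they are the same for all $X$.

Consider a routing scheme for unweighted $n$-vertex graphs with labels of at most
$L$ bits, tables of at most $M$ bits, and $b$ dynamic bits, where $2^b\leq K$. For
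a hub $v$, there are at most $2^{M+1}\cdot n^{\Delta+1}\leq2^{2L\Delta}$ possibilities
for its table and its port numbers together. So we can encode them as a state. This
state also determines $\beta_v$. Similarly, we encode a label as an address.
Therefore, for each $X$, the preprocessing of $\widehat G_X$ yields an assignment
$A_X$.

The scheme also defines a guide. Given $s$, $\tau$, and $\lambda$, the function
$\eta$ determines the static header $H$. The list $\Gamma(s,\tau,v,\tau',\lambda)$
consists of all relays to which the hub $v$ in state $\tau'$ forwards a packet with
address $\lambda$ and static header $H$, for some value of the dynamic bits. If one
of the strings is not a valid encoding, the list is empty. Each list has at most
$2^b\leq K$ elements, and $\Gamma$ does not depend on $X$.

\begin{lemma}\label{lem:route}
Let $s$ be a hub and $t$ a target. If $\delta(s,t)<(4k-1)a$ in $\widehat G_X$, then
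$A_X$ serves $(s,t)$.
\end{lemma}

\begin{proof}
We erase the loops of the route. This gives a path from $s$ to $t$ with fewer than
$(4k-1)a$ edges, and the route traverses each of its edges in the same direction.
The path does not visit $o$, since this would take at least $4ka$ edges. Hence, it
corresponds to a path $P$ in $G_X$ with fewer than $4k-1$ links. By the definition
of $\Gamma$, the path $P$ never deviates from the lists for $s$ and $t$.

The links are exactly the edges with one endpoint in $T$. Since $P$ starts outside
$T$ and ends in $T$, it has an odd number of links, and thus at most $4k-3$. There
are at least two links between consecutive hubs of $P$, and at least one after the
last hub. So $P$ contains at most $2k-1$ hubs, and hence at most $4k-3$ spokes. In
total, it has at most $8k-6\leq h$ edges. Thus, $P$ is $(s,t)$-guided.
\end{proof}

We are now ready for the main theorem.

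\begin{theorem}\label{thm:lower}
Let $k\geq1$, $b\geq0$, $M\geq1$, and $L\geq\log n$ be integers, and let
$0<\eps\leq1$. Suppose that there is a routing scheme for unweighted $n$-vertex
graphs with stretch $4k-1-\eps$, labels of at most $L$ bits, tables of at most $M$
bits, and $b$ dynamic bits. It may use designer ports and static headers of any
length. Then
\[
  M>\frac{(\eps n)^{1/k}}{5\,\big(2^{b+10}kL\big)^{64k}}.
\]
\end{theorem}

\begin{proof}
Let $K=2^b$ and $a=\lceil4k/\eps\rceil$. Then $Q=(2^{b+10}kL)^{8k}$. Suppose
that~\eqref{eq:n} holds. For every $X$, every hub $s$, and every link $e$ of $s$, the
distance from $s$ to $X(e)$ in $\widehat G_X$ is at most $a+1$. Since $\eps a\geq4k$,
we get
\[
  \delta(s,X(e))\leq(4k-1-\eps)(a+1)<(4k-1)a.
\]
By Lemma~\ref{lem:route}, the assignment $A_X$ is complete for every $X$. This
contradicts Corollary~\ref{cor:guide}. Hence, $n<a(Q^8M)^k$. The claim follows from
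$a\leq5k/\eps$ and $(5k)^{1/k}\leq5$.
\end{proof}

In the randomized schemes of~\cite{CKLR}, the tables and labels are fixed, the
source flips coins, and the \emph{expected} length of each route is bounded. In our
model, this means that $\eta$ receives an additional random string, whose
distribution does not depend on the graph. We can fix these coins in the same way
as~\cite{CKLR} do for the girth bound.

\begin{corollary}\label{cor:random}
If the scheme in Theorem~\ref{thm:lower} is randomized and has expected stretch
$4k-1-\eps$, then $M\geq n^{1/k}/(2^{b+1}kL/\eps)^{O(k)}$.
\end{corollary}

\begin{proof}
Let $a=\lceil8k/\eps\rceil$ and $K=2^b\cdot2aL$, and suppose that~\eqref{eq:n} holds.
For a link $e$ of a hub $s$, the expected length of the route from $s$ to $X(e)$ is
at most $(4k-1-\eps)(a+1)\leq(4k-1)a-4k$. By Markov's inequality, the route is
shorter than $(4k-1)a$ with probability at least $1/a$.

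Draw $2aL$ independent random strings. For each $X$, the probability that some link
has a short route under none of them is at most $|\Li|\exp(-2L)\leq1/4$. Hence, we can
fix the strings such that for at least $3/4$ of all maps $X$, every link has a short
route under one of them. Each string gives a deterministic scheme, and thus a guide
with lists of size at most $2^b$. The unions of these lists form a guide with lists of
size at most $K$. By the proof of Lemma~\ref{lem:route}, $A_X$ is complete for this
guide with probability at least $3/4$. This contradicts Corollary~\ref{cor:guide}.
So $n<a(Q^8M)^k$, with $Q=(2KD)^{8k}$, and the bound follows.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together give the complete trade-off.

\begin{corollary}\label{cor:tight}
Fix an integer $k\geq2$.
\begin{enumerate}[(i)]
\item Fix $\alpha$ with $4k-5\leq\alpha<4k-1$. For schemes with stretch $\alpha$,
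  poly-logarithmic labels, and no dynamic header, the optimal table size is
  $n^{1/k}$, up to poly-logarithmic factors.
\item Fix $\alpha<4k-5$. Every scheme with stretch $\alpha$, labels of $n^{o(1)}$
  bits, and tables of $\Ot(n^{1/k})$ bits needs $\Omega(\log n)$ dynamic bits.
\end{enumerate}
\end{corollary}

\begin{proof}
For~(i), use Theorem~\ref{thm:upper} and Theorem~\ref{thm:lower} with $b=0$. For~(ii),
apply Theorem~\ref{thm:lower} with $k-1$ in place of $k$. This yields
$2^{64(k-1)b}\geq n^{1/(k-1)-1/k-o(1)}$.
\end{proof}

\section{Conclusion}

Without dynamic headers, the trade-off of Thorup and Zwick cannot be improved, apart
from poly-logarithmic factors in the table size. It can be attained with no header at
all. Static headers, designer ports, and coin flips at the source do not change the
exponent.

Let us compare this with the known schemes that do rewrite their headers. In
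unweighted graphs, Roditty and Tov~\cite{RodittyTov} achieve stretch $5+\eps$ with
tables of $\Ot(n^{1/3})$ bits and poly-logarithmic labels and headers. By
Theorem~\ref{thm:lower}, the same stretch requires tables of $n^{1/2-o(1)}$ bits if
only $o(\log n)$ bits can be rewritten. Likewise, the schemes of
Chechik~\cite{Chechik} and of Chechik et al.~\cite{CKLR} with bounded maximum table
size cannot be made headerless, whenever their stretch is below $4k-5$. This is in
contrast to unit disk graphs, where the header can be removed while the stretch stays
$1+\eps$ and the storage stays poly-logarithmic~\cite{MulzerWillert}.

Our lower bound does not cover everything. It concerns the largest table, and it says
nothing about the average table size, because only few vertices of our graph are hubs.
It does not apply to schemes with long dynamic headers, or to routing functions that
see the port through which a packet arrives. Finally, we made no effort to optimize
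the dependence on the label size. It would be interesting to find the exact trade-off
when labels and tables are both polynomial.

\begin{thebibliography}{99}

\bibitem{AGM}
I.~Abraham, C.~Gavoille, and D.~Malkhi.
On space-stretch trade-offs: Lower bounds.
In \emph{Proc. 18th SPAA}, 2006.

\bibitem{BHV}
H.~Buhrman, J.-H.~Hoepman, and P.~Vit\'anyi.
Space-efficient routing tables for almost all networks and the incompressibility method.
\emph{SIAM J. Comput.}, 28(4), 1999.

\bibitem{Chechik}
S.~Chechik.
Compact routing schemes with improved stretch.
In \emph{Proc. 32nd PODC}, 2013.

\bibitem{CKLR}
S.~Chechik, A.~Kadria, G.~Lifshitz, and L.~Roditty.
Optimal (randomized) compact routing schemes.
arXiv:2611.04744, 2026.

\bibitem{CDGS}
S.~Coretti, Y.~Dodis, S.~Guo, and J.~Steinberger.
Random oracles and non-uniformity.
In \emph{Proc. EUROCRYPT}, 2018.

\bibitem{FraigniaudGavoille}
P.~Fraigniaud and C.~Gavoille.
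Routing in trees.
In \emph{Proc. 28th ICALP}, 2001.

\bibitem{GavoilleGengler}
C.~Gavoille and M.~Gengler.
Space-efficiency for routing schemes of stretch factor three.
\emph{J. Parallel Distrib. Comput.}, 61(5), 2001.

\bibitem{KadriaRoditty}
A.~Kadria and L.~Roditty.
Compact routing schemes in undirected and directed graphs.
In \emph{Proc. 39th DISC}, 2025. arXiv:2503.13753.

\bibitem{LenzenPattShamir}
C.~Lenzen and B.~Patt-Shamir.
Fast routing table construction using small messages.
In \emph{Proc. 45th STOC}, 2013. arXiv:1210.5774.

\bibitem{MulzerWillert}
W.~Mulzer and M.~Willert.
Routing in unit disk graphs without dynamic headers.
arXiv:2002.10841, 2020.

\bibitem{PelegUpfal}
D.~Peleg and E.~Upfal.
A trade-off between space and efficiency for routing tables.
\emph{J. ACM}, 36(3), 1989.

\bibitem{RodittyTov}
L.~Roditty and R.~Tov.
New routing techniques and their applications.
In \emph{Proc. 34th PODC}, 2015. arXiv:1407.6730.

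\bibitem{TZ01}
M.~Thorup and U.~Zwick.
Compact routing schemes.
In \emph{Proc. 13th SPAA}, 2001.

\bibitem{TZ05}
M.~Thorup and U.~Zwick.
Approximate distance oracles.
\emph{J. ACM}, 52(1), 2005.

\bibitem{Unruh}
D.~Unruh.
Random oracles and auxiliary input.
In \emph{Proc. CRYPTO}, 2007.

\bibitem{Zinovyev}
A.~Zinovyev.
Space-stretch tradeoff in routing revisited.
In \emph{Proc. 36th DISC}, 2022.

\end{thebibliography}

\end{document}
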